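\documentclass[11pt,oneside]{article}
\usepackage[english]{babel}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\rt}{rt}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cart}{\mathbin{\square}}

\title{On the routing number of the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The \emph{routing number} of a graph is the least number of steps that suffices to realize every permutation of pebbles on its vertices, where a step swaps the pebbles along the edges of a matching. We prove that the $n$-dimensional hypercube has routing number $n+O(n\log\log n/\log n)$. This answers a question of Alon, Chung and Graham from 1994; earlier upper bounds were of the form $2n-O(1)$. As part of the proof we construct random routes of length $n+o(n)$ which load the cube almost exactly uniformly, at every place and time and for every permutation.
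\end{abstract}

\section{Introduction}

\emph{Routing via matchings} is a model of parallel communication introduced by Alon, Chung and Graham~\cite{ACG}. Every vertex $x$ of a connected graph $G$ holds a pebble with destination $\pi(x)$, where $\pi$ is a permutation of $V(G)$. In one \emph{step} we choose a matching and exchange the two pebbles on each of its edges. Let $\rt(G,\pi)$ be the least number of steps that brings all pebbles to their destinations. The \emph{routing number} $\rt(G)$ is the maximum of $\rt(G,\pi)$ over all $\pi$. It has been studied for trees by Zhang~\cite{Zhang}, for cycles and complete bipartite graphs by Li, Lu and Yang~\cite{LLY}, and for expanders by Nenadov~\cite{Nenadov}, among others.

This note concerns the hypercube $Q_n$. Its diameter gives $\rt(Q_n)\ge n$, and the network of Bene\v{s}~\cite{Benes} gives $\rt(Q_n)\le 2n-1$. Alon, Chung and Graham~\cite{ACG} asked whether $\rt(Q_n)=n+o(n)$. Li, Lu and Yang~\cite{LLY} proved that
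\[
 n+1\le \rt(Q_n)\le 2n-2 \qquad (n\ge 3);
\]
see also~\cite{BR}. To our knowledge, the leading constant $2$ has not been improved.

The same factor of two appears in related models. In \emph{queueless} routing, studied by Ramras~\cite{Ramras}, a step may be any permutation that moves each pebble by distance at most one. Laing and Krumme~\cite{LK} showed that $2n-4$ such steps suffice for $n\ge4$. In the \emph{store-and-forward} model, where many pebbles may wait at one vertex, V\"ocking~\cite{Vocking} removed the factor of two and obtained $n+o(n)$ steps. Routing via matchings is more rigid than this in two ways: each vertex holds exactly one pebble at all times, and a pebble can advance only if another one moves in the opposite direction. We show that, asymptotically, these restrictions cost nothing.

\begin{thm}\label{thm:main}
As $n\to\infty$,
\[
 \rt(Q_n)=n+O\left(\frac{n\log\log n}{\log n}\right).
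\]
\end{thm}

Since a step along a matching is a queueless step, Theorem~\ref{thm:main} also determines the asymptotics of the queueless problem.

A natural first attempt is to send every pebble through a uniformly random vertex, as Valiant~\cite{Valiant} does. The load is then uniform and a typical route has length about $n$, but a few routes have length close to $2n$. Discarding the long routes may leave some vertices nearly empty at some times, which our model does not allow. The next result provides routes that are always short and whose load is controlled from below as well as from above. We regard the vertices of $Q_d$ as subsets of $[d]$ and write $+$ for symmetric difference.

\begin{thm}\label{thm:routes}
Let $d$ be sufficiently large, let $\lambda$ be an integer with $10\le\lambda\le d^{1/20}$, and put $K=4\lambda^2$ and $\Lambda=(1+9/\lambda)d/K$. There are a probability distribution $\mu$ supported on $\{u\subseteq[d]:|u|\le\Lambda\}$ and, for all $x,y\in Q_d$, a random sequence of vertices $x=Z^{x,y}_0,Z^{x,y}_1,\dots,Z^{x,y}_K=y$ such that
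\[
 \sum_{x\in Q_d}\Prob\left(Z^{x,\pi(x)}_t=p,\ Z^{x,\pi(x)}_{t+1}=p+u\right)=\left(1\pm e^{-\sqrt d}\right)\mu(u)
\]
for every permutation $\pi$ of $Q_d$, every $0\le t<K$ and all $p,u\in Q_d$.
\end{thm}

In particular, consecutive terms of $Z^{x,y}$ are always at distance at most $\Lambda$. The numerical constants, here and below, are chosen for convenience.

\subsection{Sweeping Through a Blow-Up}

To pass from Theorem~\ref{thm:routes} to Theorem~\ref{thm:main} we adapt an idea of Gir\~ao, M\'esz\'aros, Popielarz and Snyder~\cite{GMPS}. They showed that a path whose vertices are blown up into path-pairable graphs is path-pairable as soon as a cut-condition holds. Their algorithm sweeps through the classes, carries the unfinished paths into the next class in a nearly balanced way, and then uses the edges inside that class to remove the remaining surplus.

Our sweep runs through time. We set aside $o(n)$ coordinates and use them to simulate a blow-up of the remaining cube, in which each class can be rearranged arbitrarily in $O(\log\log n)$ steps. Pebbles travel between classes by translations of length about $\log n$. Between two translations we rearrange the classes and restore exact balance, and a cut-condition guarantees that this needs only a few short moves.

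\subsection{Organization and Notation}

Section~\ref{sec:blowup} develops routing in blown-up cubes. We prove Theorem~\ref{thm:routes} in Section~\ref{sec:routes}, which can be read independently, and deduce Theorem~\ref{thm:main} in Section~\ref{sec:main}. Section~\ref{sec:final} contains two questions.

The distance between $x,y\in Q_d$ is $|x+y|$, and $\bar x=x+[d]$ is the antipode of $x$. We abbreviate $x+\{i\}$ to $x+i$. The Cartesian product of graphs is denoted by $\cart$, and logarithms are to base two. Besides $\rt(Q_k)\le 2k-1$, we use two standard facts, both of which can be found in~\cite{ACG}.
\begin{itemize}
\item[(F1)] Every permutation of a finite set is a product of two involutions.
\item[(F2)] Every permutation of a product $S\times S'$ of finite sets is a product of three permutations, of which the first and third change only the $S$-coordinate and the second changes only the $S'$-coordinate.
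\end{itemize}
We also use Hoeffding's inequality: a sum of at most $d$ independent indicator variables exceeds its mean by $a$ or more with probability at most $e^{-2a^2/d}$, and the same holds for the lower tail.

\section{Routing in blown-up cubes}\label{sec:blowup}

Let $d\ge2$ and $M$ be positive integers, and let $\Omega$ be a set of $M2^d$ pebbles. A \emph{placement} is a map $f\colon\Omega\to Q_d$ that puts exactly $M$ pebbles on every vertex. We say that a \emph{round of length $\ell$} leads from a placement $f$ to a placement $g$ if $\Omega$ can be partitioned into \emph{layers} $\Omega_1,\dots,\Omega_M$ such that, for each $i$, both $f$ and $g$ map $\Omega_i$ bijectively onto $Q_d$ and
\[
 \rt\left(Q_d,\ g\circ (f|_{\Omega_i})^{-1}\right)\le \ell.
\]
Different rounds may use different layers. Our first lemma says that changing the layers is cheap in a slightly larger cube.

\begin{lemma}\label{lem:simulate}
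There is an absolute constant $C$ with the following property. Let $q\ge4$ be a power of two and let $M=q^k$, where $k\ge1$. Suppose that $\ell_1,\dots,\ell_r$ are such that every placement can be taken to every other by $r$ rounds of lengths $\ell_1,\dots,\ell_r$, in this order. Then
\[
 \rt(Q_{d+kq})\le \ell_1+\dots+\ell_r+Ckr+4kq.
\]
\end{lemma}

\begin{proof}
As in the construction of the Hamming code, label the coordinates of $Q_q$ by the elements of $\mathbb F_2^{\log q}$, and let $\mathcal C$ consist of the sets whose labels sum to zero. Every vertex has exactly one neighbour in $\mathcal C$. Hence the neighbourhoods $N(c)$, $c\in\mathcal C$, partition $Q_q$ into sets of size $q$, which we call \emph{cells}.

\begin{claim}\label{cl:cells}
A permutation of $Q_q$ that preserves every cell can be routed in $O(1)$ steps.
\end{claim}

\begin{proof}
By (F1), applied in each cell, we may assume that the permutation exchanges disjoint pairs, each of the form $\{c+i,c+j\}$ with $c\in\mathcal C$. For each such pair, give weight $1/(q-2)$ to each of the paths
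\[
 c+i,\quad c+i+l,\quad c+l,\quad c+j+l,\quad c+j\qquad (l\ne i,j).
\]
A vertex is the second or fourth vertex of at most $q$ paths, since together with the adjacent endpoint it determines both the pair and $l$. It is the middle vertex of at most $q/2$ paths, one for each pair in its cell. So the paths containing it as an inner vertex have total weight at most $3q/(2q-4)\le3$.

We round the weights by the method of Beck and Fiala~\cite{BF}. Suppose that $F>0$ paths have weight strictly between $0$ and $1$. These paths belong to at most $F/2$ pairs, and fewer than $F/2$ vertices are inner vertices of more than six of them. We can therefore vary these $F$ weights along a line, keeping the total for each pair and the inner total at each of those vertices fixed, until one of them reaches $0$ or $1$. Repeating this, we end with one path of weight $1$ for each pair. Once a vertex ceases to be protected, its inner total grows by at most six. Thus it is an inner vertex of at most nine chosen paths, and it lies on at most ten.

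Each chosen path now meets at most $45$ others, so the paths split into $46$ families of vertex-disjoint paths. Seven swaps exchange the pebbles at the ends of a path of length four and restore the inner ones. We treat the families one after another.
\end{proof}

View $Q_{kq}$ as a product of $k$ copies of $Q_q$, and call a product of $k$ cells a \emph{box}. The boxes have size $M$ and partition $Q_{kq}$. Apply (F2) repeatedly, in the same way in every box. It shows that a permutation preserving all boxes is a product of $2k-1$ such permutations, each of which acts in only one of the $k$ factors. By Claim~\ref{cl:cells} it can be routed in at most $Ck$ steps.

Now take a permutation of $Q_{kq}\cart Q_d$. By (F2), after at most $2kq$ steps inside the copies of $Q_{kq}$, the pebbles in each copy of $Q_d$ have destinations with distinct $Q_d$-coordinates. For each box $B$, the present and the final $Q_d$-coordinates of the pebbles in $B\times Q_d$ are therefore two placements. Take $r$ rounds leading from the first to the second.

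We perform the $j$th round for all boxes simultaneously. In $Ck$ steps, rearrange every set $B\times\{p\}$ so that each layer occupies its own copy of $Q_d$. Then route inside these copies for $\ell_j$ steps. After the last round every pebble has the correct $Q_d$-coordinate, and at most $2kq$ further steps finish the routing.
\end{proof}

Next we show that small corrections are cheap. The difficulty is that a correction may shift pebbles around a very long cycle, even though each pebble moves only a short distance. We deal with this by filling long cycles with squares.

\begin{lemma}\label{lem:correct}
Let $a$ be a positive integer with $M\ge12d^4a$. Let $f$ and $g$ be placements such that $|f(\omega)+g(\omega)|\le2$ for all $\omega\in\Omega$. Suppose that for every vertex $p$ at most $a$ pebbles satisfy $f(\omega)=p\ne g(\omega)$. Then two rounds of length $3$ lead from $f$ to $g$.
\end{lemma}

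\begin{proof}
We use the usual chain complex of the solid cube, so that a circulation on $Q_d$ is a $1$-chain $\phi$ with $\partial\phi=0$. A \emph{square} is a two-dimensional face, and $\|\cdot\|$ denotes the largest absolute value of a coefficient.

\begin{claim}\label{cl:fill}
For every integer circulation $\phi$ there is an integer $2$-chain $\psi$ with $\partial\psi=\phi$ and $\|\psi\|\le\|\phi\|+d$.
\end{claim}

\begin{proof}
The complex is the $d$th tensor power of the complex with basis $v_0,v_1,e$ and $\partial e=v_1-v_0$. On the latter define linear maps by
\[
 Pv_0=Pv_1=\tfrac12(v_0+v_1),\qquad Sv_1=-Sv_0=\tfrac12e,\qquad Pe=Se=0.
\]
Then $\partial S+S\partial=I-P$ and $P\partial=\partial P=0$. By telescoping, the map
\[
 H=\sum_{i=1}^d P^{\otimes(i-1)}\otimes S\otimes I^{\otimes(d-i)}
\]
satisfies $\partial H+H\partial=I-P^{\otimes d}$, and so $\partial H\phi=\phi$. A square with directions $i<j$ receives a contribution only from the $i$th summand, namely $2^{-i}$ times a signed sum of $2^i$ coefficients of $\phi$. Hence $\|H\phi\|\le\|\phi\|$.

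As the solid cube is contractible, $\phi=\partial\psi_0$ for some integer $2$-chain $\psi_0$, and $H\phi-\psi_0=\partial\chi$ for some real $3$-chain $\chi$. Put $\psi=\psi_0+\partial\lfloor\chi\rfloor$, rounding each coefficient down. Then $\partial\psi=\phi$. Every square lies in $d-2$ three-dimensional faces, so $\|\psi-H\phi\|\le d$.
\end{proof}

Call a directed cycle on two, three or four vertices \emph{short} if its vertices lie in one square; its arcs may be diagonals. Suppose that we have a family of short cycles, at most $3d^3a$ through each vertex, and that every arc has its own pebble at its tail. We first observe that one round of length $3$ moves all these pebbles along their arcs and leaves all other pebbles in place.

Indeed, choose a square containing each cycle. If the square of a cycle meets a given square, then the cycle contains one of the fewer than $4d$ vertices within distance one of the given square. So each chosen square meets fewer than $12d^4a\le M$ others, and we can colour the cycles with $M$ colours so that cycles of the same colour have disjoint squares. Put the pebbles of the cycles of colour $i$ into layer $i$, and complete the layers arbitrarily. Each layer is then permuted within disjoint squares, and $\rt(Q_2)\le3$.

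Now let $\Gamma$ be the directed multigraph with an arc from $f(\omega)$ to $g(\omega)$ for each pebble $\omega$ that has to move. At every vertex its in-degree equals its out-degree, which is at most $a$. The \emph{net flow} of a directed multigraph from $p$ to $p'$ is the number of arcs from $p$ to $p'$ minus the number from $p'$ to $p$.

For each arc $pp'$ of $\Gamma$ with $|p+p'|=2$, choose a common neighbour $w$ and take the triangle $p\to p'\to w\to p$. Every vertex lies on at most $(d+2)a$ of these triangles. Subtracting their net flows from that of $\Gamma$ replaces each such arc by the path $p\to w\to p'$, and so leaves an integer circulation $\phi$ on $Q_d$. An arc contributes only to edges containing one of its ends, whence $\|\phi\|\le4a$. By Claim~\ref{cl:fill}, $\phi$ is the net flow of a family of directed $4$-cycles, at most $4a+d$ around each square. Let $\Gamma'$ be the union of these cycles and the triangles. It has the same net flow as $\Gamma$, and its out-degrees are at most
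\[
 (d+2)a+\binom d2(4a+d)\le 2d^3a.
\]

Identify multigraphs with their matrices of arc multiplicities. Since the net flows agree, $\Gamma'-\Gamma$ is symmetric. Let $\Sigma$ and $\Sigma'$ be its positive and negative parts. Both are unions of short cycles on two vertices, and
\[
 \Gamma+\Sigma=\Gamma'+\Sigma'.
\]
Thus $\Gamma+\Sigma$ is a union of short cycles, at most $3d^3a\le M$ through each vertex. The arcs of $\Gamma$ already have pebbles. To each arc of $\Sigma$ assign its own pebble at its tail, chosen among those with $f(\omega)=g(\omega)$. In the first round we move the pebbles along all arcs of $\Gamma+\Sigma$. In the second round we send the pebbles of $\Sigma$ back, which is possible because reversing $\Sigma$ gives $\Sigma$ again.
\end{proof}

We can now carry out the sweep. It turns an approximately balanced plan into an exact routing.

\begin{lemma}\label{lem:sweep}
Let $\cV$ be a family of $R$ sets of size at most $L$ that induces a connected subgraph of $Q_d$. Let $E$ be a positive integer, and let $M_v\ge100d^6R^2E$, $v\in\cV$, be integers with sum $M$. Suppose that $w_0,\dots,w_T\colon\Omega\to Q_d$ are maps such that $w_0$ and $w_T$ are placements and, for every $1\le t\le T$,
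\begin{itemize}
\item[(a)] $w_{t-1}(\omega)+w_t(\omega)\in\cV$ for every pebble $\omega$;
\item[(b)] for all $p\in Q_d$ and $v\in\cV$, the number of pebbles with $w_{t-1}(\omega)=p$ and $w_t(\omega)=p+v$ differs from $M_v$ by at most $E$.
\end{itemize}
Then $w_T$ can be reached from $w_0$ by $3T+2$ rounds, where every third round has length $L$ and the others have length $3$.
\end{lemma}

\begin{proof}
Let $G$ be the Cartesian product of $Q_d$ and the subgraph induced by $\cV$. We call its vertices $(p,v)$ \emph{slots}. The graph $G$ has maximum degree at most $2d$, and it satisfies the cut-condition
\begin{equation}\label{eq:cut}
 R\cdot e(X,X^c)\ge\min(|X|,|X^c|)\qquad\text{for all }X\subseteq V(G).
\end{equation}
To see this, join every ordered pair of slots by first correcting the coordinates of $p$ in increasing order and then following a path in $\cV$. An edge of the first kind is used $2^dR$ times, and an edge of the second kind at most $2^dR^2=R|G|$ times. Hence $R|G|\cdot e(X,X^c)\ge2|X||X^c|$, which gives~\eqref{eq:cut}.

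Fix $t$, and put each pebble $\omega$ into the slot $(w_{t-1}(\omega),\,w_{t-1}(\omega)+w_t(\omega))$. The \emph{surplus} of $(p,v)$ is the number of its pebbles minus $M_v$. The surpluses sum to zero, so by (b) a set $X$ has total surplus at most $E\min(|X|,|X^c|)$. By~\eqref{eq:cut} and the max-flow min-cut theorem, there is an integer flow in $G$ that carries at most $RE$ on each edge and whose net outflow at each slot is the surplus. A slot sends out at most $2dRE$ units, and it holds at least $M_v-E\ge2dRE$ pebbles. We can therefore realize the flow by reassigning at most $2dRE$ of the original pebbles of each slot to adjacent slots. No pebble is reassigned twice, and afterwards every slot $(p,v)$ holds exactly $M_v$ pebbles.

Let $(f_t(\omega),v_t(\omega))$ be the resulting slot of $\omega$, and put $g_t(\omega)=f_t(\omega)+v_t(\omega)$. For each $v$, split the pebbles with $v_t(\omega)=v$ into $M_v$ layers, on each of which $f_t$ is a bijection. These layers are to be translated by $v$, which takes $|v|$ perfect matchings. So $f_t$ and $g_t$ are placements, and a round of length $L$ leads from $f_t$ to $g_t$.

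Put $g_0=w_0$ and $f_{T+1}=w_T$. It remains to get from $g_t$ to $f_{t+1}$ for $0\le t\le T$. Both $g_t(\omega)$ and $f_{t+1}(\omega)$ are within distance one of $w_t(\omega)$, and both equal $w_t(\omega)$ unless $\omega$ was reassigned at stage $t$ or $t+1$. If $g_t(\omega)=p$, then there are $d+1$ possibilities for $w_t(\omega)$, and each leaves $R$ possible original slots at either stage. Hence at most
\[
 (d+1)\cdot2R\cdot2dRE\le 8d^2R^2E
\]
pebbles satisfy $g_t(\omega)=p\ne f_{t+1}(\omega)$. Since $M\ge 12d^4\cdot8d^2R^2E$, Lemma~\ref{lem:correct} supplies the two rounds we need.
\end{proof}

\section{Proof of Theorem \ref{thm:routes}}\label{sec:routes}

A pebble will head for a random intermediate vertex, but it will turn straight towards its destination as soon as it is in danger of arriving late. This rule is a delayed, discrete version of coupling by reflection~\cite{LR}, applied to walks starting at $x$ and at $\bar y$.

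Put
\[
 m=K/2,\qquad h=d/K,\qquad s=d/\lambda,
\]
so that $\Lambda\le2h$, $s\ge40h$ and $s^2/d=4h$. We call a quantity \emph{negligible} if it is at most $d^{O(1)}\exp(-d^{2/3})$. The \emph{jumps} of a sequence of vertices are the symmetric differences of consecutive terms, and a jump is \emph{light} if it has size at most $\Lambda$.

Give every coordinate an independent uniform label in $[K]$, and let $A_r$ be the set of coordinates with label at most $r$. Each set $A_{r+1}\setminus A_r$ has distribution
\[
 \nu(u)=K^{-|u|}(1-1/K)^{d-|u|}.
\]
Given $x$ and $y$, let $X_r=x+A_r$ and $Y_r=\bar y+A'_r$ for $0\le r\le K$, where $(A'_r)$ is an independent copy of $(A_r)$. Both are Markov chains, with $X_0=x$ and $Y_K=y$. Given $Y_r=w$, the chain $Y$ flips each coordinate of $w+y$ in one of its remaining $K-r$ jumps, chosen uniformly and independently. We call this continuation the \emph{bridge} from $w$ at time $r$. For $0<r<K$ we have
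\begin{equation}\label{eq:ratio}
 \frac{\Prob(X_r=w)}{\Prob(Y_r=w)}=\left(\frac r{K-r}\right)^{|w+x|-|w+\bar y|}.
\end{equation}

Let $W=W^{x,y}$ follow $X$ up to time $m$ and then continue by a bridge. Equivalently, $W_m$ is uniform, the coordinates of $x+W_m$ are flipped in random jumps of the first half, and those of $W_m+y$ in random jumps of the second half. In particular, the reversal of $W^{x,y}$ is distributed as $W^{y,x}$. We say that
\begin{itemize}
\item $W$ is \emph{regular} if $\bigl||A_r|-rh\bigr|\le s$ for all $0\le r\le m$, where $A_r=W_r+x$;
\item $W$ is \emph{late} at time $r$ if $|W_r+\bar y|<rh-3s$.
\end{itemize}
These terms apply to the reversal of $W$ with the roles of $x$ and $y$ exchanged. Note that $W$ is never late at time $0$. If $W$ is regular and $r\le r'\le m$, then $|W_r+W_{r'}|\le(r'-r)h+2s$. So if it is also late at time $r$, then
\begin{equation}\label{eq:late}
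 |W_{r'}+\bar y|<r'h-s\qquad\text{for all } r\le r'\le m.
\end{equation}

If $W$ is regular and is late at some time before $m$, we take a \emph{forward shortcut}: we keep $W$ up to the first such time and replace the rest by a fresh bridge. A \emph{backward shortcut} is the same operation applied to the reversal of $W$. By~\eqref{eq:late} with $r'=m$, a forward shortcut requires $|W_m+y|>mh+s$, so that the reversal is not regular. Symmetrically, a regular $W$ has no backward shortcut. Thus at most one shortcut applies. Let $U=U^{x,y}$ be the resulting sequence, with $U=W$ if neither applies. The reversal of $U^{x,y}$ is distributed as $U^{y,x}$.

\begin{claim}\label{cl:light}
Condition on $W_0,\dots,W_m$. If $W$ is regular and its first $m$ jumps are light, then all jumps of $U$ are light except with negligible probability.
\end{claim}

\begin{proof}
Let $r\ge1$ be the time of the forward shortcut, or $r=m$ if there is none. In both cases $U$ agrees with $W$ up to time $r$ and then follows a bridge. As $W$ is not late at time $r-1$,
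\[
 |W_r+y|\le d-(r-1)h+3s+\Lambda\le(K-r)h+4s.
\]
The size of each later jump is therefore binomial with mean at most $h+4s/m=(1+8/\lambda)h$. It exceeds $\Lambda$ with probability at most $\exp(-2h^2/(\lambda^2d))=\exp(-d/(8\lambda^6))$, which is negligible.
\end{proof}

By Hoeffding's inequality, the hypotheses of Claim~\ref{cl:light} fail with negligible probability. Hence, for all $x$ and $y$, the probability that $U^{x,y}$ has a jump which is not light is negligible. We define $Z^{x,y}$ to be $U^{x,y}$ conditioned on all its jumps being light, and $\mu$ to be $\nu$ conditioned on $|u|\le\Lambda$. This last conditioning also discards negligible mass.

Now fix $\pi$, $t$, $p$ and $u$. We may assume that $|u|\le\Lambda$, since otherwise both sides in the theorem vanish. Let $\cE$ be the set of sequences that are at $p$ at time $t$ and at $p+u$ at time $t+1$. In all sums over $x$ below, $y$ stands for $\pi(x)$. For each chain $(A_r)$ with $A_{t+1}\setminus A_t=u$ there is exactly one $x$ with $X\in\cE$, and similarly for $Y$. As $\pi$ is a bijection, it follows that
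\begin{equation}\label{eq:uniform}
 \sum_x\Prob(X\in\cE)=\sum_x\Prob(Y\in\cE)=\nu(u).
\end{equation}
The next two claims say that the shortcuts add very little to this load and remove very little from it.

\begin{claim}\label{cl:upper}
We have
\[
 \sum_x\Prob(U\in\cE\text{ and a forward shortcut starts at a time }r\le t)\le me^{-4s/m}\,\nu(u).
\]
\end{claim}

\begin{proof}
A forward shortcut can start from $w$ at time $r$ only if $1\le r<m$, $X_r=w$ and $|w+x|-|w+\bar y|>2s$. Since $r/(K-r)\le(m-1)/(m+1)\le e^{-2/m}$, equation~\eqref{eq:ratio} shows that this happens with probability at most $e^{-4s/m}\Prob(Y_r=w)$. Given that it happens, $U\in\cE$ with probability $\Prob(Y\in\cE\mid Y_r=w)$. Summing over $w$ gives at most $e^{-4s/m}\Prob(Y\in\cE)$. Now sum over $r$ and $x$ and use~\eqref{eq:uniform}.
\end{proof}

\begin{claim}\label{cl:lower}
If $t<m$, then
\[
 \sum_x\Prob(U\in\cE\text{ and all jumps of $U$ are light})\ge(1-\delta)\nu(u),
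\]
where $\delta$ is negligible.
\end{claim}

\begin{proof}
By~\eqref{eq:uniform}, the formula $\Prob^*(\,\cdot\,)=\nu(u)^{-1}\sum_x\Prob(\,\cdot\,\cap\{X\in\cE\})$ defines a probability measure. Under $\Prob^*$ the coordinates in $u$ have label $t+1$, the other labels are independent and uniform in $[K]\setminus\{t+1\}$, and $x=p+A_t$. The mean of $|A_r|-rh$ is $(h-|u|)r/(K-1)$ for $r\le t$, and $(|u|-h)(K-r)/(K-1)$ for $r>t$. For $r\le m$ it is thus at most $h$ in absolute value. Each jump of $X$ other than the prescribed one has mean size at most $d/(K-1)\le(1+1/\lambda)h$. By Hoeffding's inequality, $W$ is regular and its first $m$ jumps are light, except with negligible $\Prob^*$-probability.

Next we bound the $\Prob^*$-probability that $W$ is regular and is late at some time $r\le t$. This requires $t\ge1$ and, by~\eqref{eq:late},
\[
 |p+\bar y|<th-s\le|p+x|.
\]
For such $x$, equation~\eqref{eq:ratio} gives $\Prob(X_t=p)\le\Prob(Y_t=p)$. Moreover,
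\[
 \Prob(X\in\cE\mid X_t=p)\le(K-t)^{-|u|}\le2^{|u|}(1-1/K)^{-d}\,\nu(u)\le e^{4h}\nu(u).
\]
So the probability in question is at most
\[
 e^{4h}\sum_{y:\,|p+\bar y|<th-s}\Prob(Y_t=p)=e^{4h}\,\Prob(|A'_t|<th-s)\le e^{4h-2s^2/d}=e^{-4h},
\]
which is negligible.

Outside these exceptional events, which depend only on $x$ and $W_0,\dots,W_m$, there is no backward shortcut and no forward shortcut at a time $r\le t$. Then $U$ agrees with $X$ up to time $t+1$, and so $U\in\cE$. Claim~\ref{cl:light} completes the proof.
\end{proof}

Reversing time and replacing $\pi$ by $\pi^{-1}$ if necessary, we may assume that $t<m$. If $U\in\cE$, then either $X\in\cE$, or the jump of $U$ from time $t$ to time $t+1$ belongs to a forward or a backward shortcut. Claim~\ref{cl:upper} holds for every $0\le t<K$, so by reversal it bounds the contribution of backward shortcuts too. Therefore
\[
 \sum_x\Prob(U\in\cE)\le\left(1+2me^{-4s/m}\right)\nu(u),
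\]
and the relative error is negligible because $4s/m=2d/\lambda^3$. Claim~\ref{cl:lower} gives the matching lower bound. Passing from $U$ and $\nu$ to $Z$ and $\mu$ introduces only negligible relative errors. For large $d$ the total relative error is below $e^{-\sqrt d}$, as required.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Since $\rt(Q_n)\ge n$, only the upper bound needs proof. Let $n$ be large and put $\lambda=\lceil\log n\rceil$. Let $q$ be the power of two with $\sqrt n\le q<2\sqrt n$, let $k$ be the least integer with $q^k\ge\lambda^{50\lambda}$, and put $M=q^k$ and $d=n-kq$. Then
\[
 k=O(\log\log n),\qquad d=(1-o(1))n,\qquad n=M^{o(1)},\qquad M\le e^{\sqrt d}.
\]
Take $K$, $\Lambda$, $\mu$ and the sequences $Z^{x,y}$ from Theorem~\ref{thm:routes}.

There are far more than $M$ possible jumps, so we cut them into pieces from a small family. Partition $[d]$ into $\lceil d/\lambda^4\rceil$ blocks of size at most $\lambda^4$. Let $\cV$ consist of all sets of size at most $\lambda$ that lie inside one block, including the empty set. This family is closed under taking subsets, so it induces a connected subgraph of $Q_d$. Its size $R$ satisfies
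\[
 R\le d(\lambda^4+1)^\lambda\le\lambda^{5\lambda}\le M^{1/10}.
\]
Put $J=\lfloor\Lambda/\lambda\rfloor+\lceil d/\lambda^4\rceil+2$ and $T=KJ$.

\begin{claim}\label{cl:rounds}
Every placement $f$ can be taken to every placement $g$ by $3T+2$ rounds, where every third round has length $\lambda$ and the others have length $3$.
\end{claim}

\begin{proof}
Every $u$ with $|u|\le\Lambda$ is a disjoint union of $J-2$ members of $\cV$, some of which may be empty. Fix such a representation for each $u$. A \emph{random list for $u$} is obtained by adding two copies of a uniformly random member of $\cV$ and putting the $J$ sets in uniformly random order. Its entries sum to $u$. The probability $\sigma_u(v)$ that its $j$th entry equals $v$ does not depend on $j$, and the two extra entries ensure that $\sigma_u(v)\ge1/(JR)$ for every $v\in\cV$.

Let $\rho(v)=\sum_u\mu(u)\sigma_u(v)$, and choose integers $M_v$ with sum $M$ and $|M_v-M\rho(v)|\le1$. With $E=\lceil M^{3/5}\rceil+2$ we have
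\[
 M_v\ge\frac M{JR}-1\ge M^{9/10-o(1)}\qquad\text{and}\qquad 100d^6R^2E\le M^{4/5+o(1)}.
\]
So these numbers meet the requirement of Lemma~\ref{lem:sweep}.

Independently for each pebble $\omega$, sample $Z^\omega=Z^{f(\omega),g(\omega)}$ and replace each of its jumps $u$ by the $J$ entries of a fresh random list for $u$. This gives a sequence
\[
 f(\omega)=w_0(\omega),\ w_1(\omega),\ \dots,\ w_T(\omega)=g(\omega)
\]
satisfying condition (a) of Lemma~\ref{lem:sweep}. We show that (b) holds with positive probability.

The pairs $(f(\omega),g(\omega))$ form an $M$-regular bipartite multigraph, which by K\"onig's theorem splits into $M$ permutations. Theorem~\ref{thm:routes} therefore gives
\begin{equation}\label{eq:load}
 \sum_\omega\Prob\left(Z^\omega_t=p',\ Z^\omega_{t+1}=p'+u\right)=\left(1\pm e^{-\sqrt d}\right)M\mu(u)
\end{equation}
for all $t$, $p'$ and $u$. Fix $0\le t<K$, $1\le j\le J$, $p\in Q_d$ and $v\in\cV$. Let $N$ count the pebbles with $w_{tJ+j-1}(\omega)=p$ and $w_{tJ+j}(\omega)=p+v$. Write $\sigma_u(b,v)$ for the probability that the first $j-1$ entries of a random list for $u$ sum to $b$ and the $j$th entry is $v$. Applying~\eqref{eq:load} with $p'=p+b$, we obtain
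\[
 \mathbb E N=\sum_{u,b}\sigma_u(b,v)\left(1\pm e^{-\sqrt d}\right)M\mu(u)=\left(1\pm e^{-\sqrt d}\right)M\rho(v).
\]
Since $M\le e^{\sqrt d}$, it follows that $|\mathbb EN-M_v|\le2$.

Now $N$ is a sum of independent indicator variables with mean at most $2M$. By Bernstein's inequality, $|N-\mathbb EN|>M^{3/5}$ with probability at most $2\exp(-M^{1/5}/5)$. There are only $T2^dR=e^{O(n)}$ choices of $t$, $j$, $p$ and $v$, and $n=M^{o(1)}$. So with positive probability $|N-M_v|\le E$ for all of them, and Lemma~\ref{lem:sweep} applies with $L=\lambda$.
\end{proof}

Finally,
\[
 T\lambda\le K\Lambda+K\lambda\left(\frac d{\lambda^4}+3\right)=\left(1+\frac{13}\lambda\right)d+12\lambda^3,
\]
and in particular $T=O(n/\log n)$. By Claim~\ref{cl:rounds} and Lemma~\ref{lem:simulate},
\[
 \rt(Q_n)\le T\lambda+6(T+1)+Ck(3T+2)+4kq\le n+O\left(\frac{n\log\log n}{\log n}\right).
\]
This proves the theorem.\qed

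\section{Final remarks and open problems}\label{sec:final}

Theorem~\ref{thm:main} determines the leading term of $\rt(Q_n)$, but the second term remains far from understood. Our error term comes from the steps spent rearranging boxes, during which the pebbles make no progress. In the other direction we know of nothing better than the bound $n+1$ of~\cite{LLY}.

\begin{question}
Is $\rt(Q_n)-n$ bounded? Is it at least $O(n^{1-\varepsilon})$ for some $\varepsilon>0$?
\end{question}

The hypercube is the $n$th Cartesian power of $K_2$. For any connected graph $G$, fact (F2) shows that the routing number of its $n$th power $G^n$ lies between $n\operatorname{diam}(G)$ and $(2n-1)\rt(G)$. Our argument uses that the translations of the cube are products of perfect matchings, and that the diameter of the cube is twice its average distance. Both properties already fail for $G=K_3$.

\begin{question}
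Does $\rt(G^n)/n$ converge for every connected graph $G$? For which graphs is the limit equal to the diameter of $G$?
\end{question}

\end{document}
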